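\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Question}[Theorem]{Question}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\DD}{D}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Stiffness of Minimal Models and the Odd Case of Quillen's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quillen conjectured in 1970 that the Andr\'e--Quillen dimension of a homomorphism of noetherian rings, when finite, is at most~2. We prove that in characteristic zero it is never an odd number greater than~1. More generally, nonzero Andr\'e--Quillen homology in an odd degree $n\geq 3$ forces nonzero homology in an even degree above $n$. No hypothesis is made on flat dimension or on the singularities of the rings.

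The reason is a stiffness property of minimal multiplicative resolutions: however the variables are chosen, each one of odd degree at least~3 occurs in the boundary of another. The proof uses Mathew's residue fields for periodic differential graded algebras. We do not settle the even case, but we show that dimension~4 cannot occur at one point of a connected spectrum without occurring at all of them.

MSC: 13D03, 13D02, 13D22, 16E45, 55P43.

Keywords: cotangent complex; Quillen's conjecture; minimal model; stiffness; quasi-complete intersection; nilpotence.
\end{abstract}

\section{Introduction}
All rings in this note are commutative and contain $\Q$. They are noetherian unless the contrary is said, and $(R,\fm,k)$ denotes a local one. For a homomorphism $\varphi:R\to S$ we write $\DD_n(S|R;-)$ for the Andr\'e--Quillen homology functors, and $k(\fp)$ for the residue field at a prime $\fp$ of $S$. The Andr\'e--Quillen dimension of $\varphi$ is the supremum of those $n$ for which $\DD_n(S|R;-)\neq 0$. It can be tested on the fields $k(\fp)$ \cite[Suppl.~29]{An}. Quillen conjectured \cite[(5.6)]{Q} that this dimension is either infinite or at most~2. Maps of dimension at most~2 are called quasi-complete intersections \cite{AHS}.

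For maps of finite flat dimension the conjecture was proved by Avramov and Halperin in characteristic zero \cite{AH} and by Avramov in general \cite{Av}; see also \cite{BI}. Avramov and Iyengar proved it for algebra retracts \cite{AI}, and further cases are listed in \cite{SW}. Positive characteristic is the subject of a recent paper of Sch\"urg \cite{Sch}. The earlier result closest to ours is recorded in the introduction of \cite{AI}: in characteristic zero, odd dimensions greater than~1 do not occur for local homomorphisms which are large in the sense of Levin. We shall exclude them for all homomorphisms.

Our point of view comes from Simon and Strooker \cite{SS}. They called a minimal finite free resolution stiff when, for all choices of bases, each column of its $i$-th matrix generates an ideal of grade at least $i$. They showed that stiffness over Gorenstein rings is equivalent to Hochster's Canonical Element Conjecture, which has since become a theorem through the work of Y.~Andr\'e \cite{YA}. Quillen's conjecture asks about finite resolutions of another kind. A surjection $R\to S$ of local rings has a minimal model $R[X]$, which is a resolution of $S$ by a free graded-commutative $R$-algebra. The conjecture says that if $X$ is finite, then all its members have degree 1 or~2.

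Here too one has to allow for choices. Take $R=\Q[[s,t]]/(t^2)$ and $S=\Q$. The model has variables $x_1,x_2,y$ with $\partial x_1=s$, $\partial x_2=t$ and $\partial y=tx_2$. Thus $x_1$ occurs in the boundary of no variable. If we use $x_2'=x_1+x_2$ in place of $x_2$, then $\partial y=tx_2'-tx_1$, and $x_1$ does occur.

\begin{Definition}
A minimal model $R[X]$ is \emph{stiff} if, however the variables $X$ are chosen, every $x\in X$ of odd degree at least~3 occurs in the boundary of some other variable. In other words, the subalgebra $R[X\setminus\{x\}]$ is never closed under the differential.
\end{Definition}

Our results are the following.

\begin{Theorem}\label{stiff}
The minimal model of every surjection of noetherian local $\Q$-algebras is stiff.
\end{Theorem}

\begin{Theorem}\label{even}
Let $\varphi:R\to S$ be a homomorphism of noetherian $\Q$-algebras, $\fp$ a prime of $S$, and $n\geq3$ an odd integer. If $\DD_n(S|R;k(\fp))\neq0$, then $\DD_j(S|R;k(\fp))\neq0$ for some even $j>n$. Consequently:
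\begin{enumerate}
\item[(i)] the Andr\'e--Quillen dimension of $\varphi$ is not an odd integer greater than~$1$;
\item[(ii)] if $m\geq2$ and $\DD_j(S|R;-)=0$ for all even $j\geq 2m$, then $\DD_j(S|R;-)=0$ for all $j\geq 2m-1$.
\end{enumerate}
\end{Theorem}

This falls short of the conjecture, because it leaves the even dimensions $4,6,\dots$. About the first of these we can say a little more.

\begin{Theorem}\label{four}
Let $\varphi:R\to S$ be essentially of finite type and of Andr\'e--Quillen dimension at most~$5$, with $\Spec S$ connected. If $R\to S_\fp$ is a quasi-complete intersection for one prime $\fp$ of $S$, then so is $\varphi$.
\end{Theorem}

The results of \cite{SS} are not used in the proofs. In that paper a resolution is tested against big Cohen--Macaulay modules. We test it against maps to the graded field $k[w,w^{-1}]$, with $w$ of degree~2. The one deep ingredient is a theorem of Mathew \cite{M}, quoted as Theorem~\ref{mathew} below. It allows us to compare such a map with its twist by a root of unity.

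\section{Preliminaries}
Our dg algebras are graded-commutative, contain $\Q$ and have a differential of degree $-1$. They may be nonzero in negative degrees. We call one \emph{trivial} if all its homology vanishes. A dg algebra which maps to a nontrivial one is itself nontrivial.

By a \emph{semifree extension} of $(R,\fm,k)$ we mean a dg algebra $A=R[X]$ as follows. The set $X$ is the disjoint union of finite sets $X_n$ of variables of degree $n\geq1$. The odd variables are exterior, the even ones are polynomial, and $\partial X_1\subset\fm$. Each $\HH_j(A)$ is then a finitely generated $R$-module. There is an augmentation $A\to k$ which kills $\fm$ and $X$. An element is \emph{decomposable} if it lies in $\fm A+(X)^2$.

A \emph{minimal model} of a surjection $R\to S$ is a semifree extension with homology $S$, concentrated in degree~0, in which all variables have decomposable boundaries. Minimal models exist \cite[\S2]{AI}. In characteristic zero the cotangent complex of $R\to S$ is represented by a minimal complex of free $S$-modules with basis $X$ \cite[\S9]{Q}, \cite{AH}. Hence
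\begin{equation}\label{dev}
\ve_n:=\operatorname{card}X_n=\dim_k\DD_n(S|R;k).
\end{equation}
For an arbitrary $\varphi$ and a prime $\fp$ of $S$, one takes a Cohen factorization of the induced local map to $\widehat{S_\fp}$ and a minimal model of its surjective part. Then $\operatorname{card}X_n=\dim_{k(\fp)}\DD_n(S|R;k(\fp))$ for $n\geq2$ \cite[\S\S3--4]{Av}.

Two exact sequences describe the effect of adjoining one variable. If $D=D'[x]$, with $x$ odd and $\partial x=z$ of degree $p$, we have
\begin{equation}\label{odd}
\HH_{j+1}(D)\to\HH_{j-p}(D')\stackrel{z}{\to}\HH_j(D')\to\HH_j(D)\to\HH_{j-p-1}(D').
\end{equation}
If $D=D'[y]$, with $y$ of even degree $q>0$, then differentiation with respect to $y$ is a surjective chain map with kernel $D'$. This gives
\begin{equation}\label{ev}
\HH_{j+1}(D)\to\HH_{j+1-q}(D)\to\HH_j(D')\to\HH_j(D).
\end{equation}

\begin{Lemma}\label{fibre}
Let $A$ be a semifree extension of $R$ and $z$ a cycle of even positive degree. Suppose that $\HH(A)$ is unbounded and that multiplication by $z$ is bijective on it in high degrees. Then the class of $z$ in $\HH(k\otimes_RA)$ is not nilpotent.
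\end{Lemma}
\begin{proof}
The homology of $A[z^{-1}]$ is nonzero, and finitely generated over $R$ in each degree. Both properties survive tensoring with the Koszul complex on an element of $\fm$, by Nakayama's lemma. So $E\otimes_RA[z^{-1}]$ has nonzero homology, where $E$ is the Koszul complex on generators of $\fm$. The homology of $E$ has finite length, so in the derived category $E$ is built from shifts of $k$ by finitely many cones. Therefore $k\Lt_RA[z^{-1}]\neq0$. Since $A[z^{-1}]$ is a filtered colimit of bounded below complexes of free modules, this derived tensor product is $(k\otimes_RA)[z^{-1}]$.
\end{proof}

Every local ring has a flat local extension whose residue field is uncountable and algebraically closed, and whose maximal ideal is generated by the old one \cite[$0_{\rm III}$, 10.3.1]{EGA}. We call such a field \emph{large}.

Put $K=k[w^{\pm1}]$, with $|w|=2$ and zero differential. A \emph{point} of a semifree extension $A$ is a morphism of dg $R$-algebras $v:A\to K$. It kills $\fm$ and every element of odd degree. The next lemma rests on Halperin's device of passing to the pure part of a differential \cite{H}.

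\begin{Lemma}\label{point}
Let $k$ be large and let $k[X]$ be a semifree extension of $k$. If $z$ is a cycle of even positive degree whose class is not nilpotent, then there is a point $v$ of $k[X]$ with $v(z)\neq0$.
\end{Lemma}
\begin{proof}
Let $J$ be the dg ideal generated by the odd variables and their boundaries. The algebra $C=k[X]/J$ lives in even degrees, so its differential is zero.

Suppose that $z^r\in J$. By the Leibniz rule we can then write $z^r=\partial a+\sum h_ix_i$, a finite sum in which the $x_i$ are odd variables. The cycle $\sum h_ix_i$ is nilpotent, since it lies in an ideal generated by finitely many odd elements. This contradicts the hypothesis on $z$.

So $C[z^{-1}]$ is a nonzero commutative $k$-algebra of countable dimension. As $k$ is large, there is a $k$-algebra map $\alpha:C[z^{-1}]\to k$. Define $v(a)=\alpha(a)w^{|a|/2}$ for $a$ of even degree, and $v(a)=0$ for $a$ of odd degree.
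\end{proof}

The homotopy theory of dg algebras over $\Q$ agrees with that of rational $E_\infty$-rings \cite[7.1.4.11]{L}. We may therefore state Mathew's existence and nilpotence theorems for residue fields as follows. Part (ii) is the nilpotence theorem applied to the element~1.

\begin{Theorem}[Mathew \cite{M}]\label{mathew}
Let $B$ be a dg algebra over $\Q$ such that $\HH_2(B)$ contains a unit, the ring $\HH_0(B)$ is noetherian, and $\HH_1(B)$ is a finitely generated module over it.
\begin{enumerate}
\item[(i)] For each prime $\fq$ of $\HH_0(B)$ there is a dg $B$-algebra $B(\fq)$ with no odd homology, such that $\HH_0(B)\to\HH_0(B(\fq))$ is the natural map to the residue field at $\fq$.
\item[(ii)] If $C$ is a dg $B$-algebra and $C\Lt_BB(\fq)$ is trivial for all $\fq$, then $C$ is trivial.
\end{enumerate}
\end{Theorem}

Given a morphism $v:B\to K$, we write $K_v$ for $K$ regarded as a $B$-algebra through $v$.

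\begin{Corollary}\label{meet}
Let $B$ be as in Theorem~\ref{mathew}. If two morphisms $v,v':B\to K$ induce the same map on $\HH_0(B)$, then $K_v\Lt_BK_{v'}$ is nontrivial.
\end{Corollary}
\begin{proof}
Let $\fp$ be the kernel of the common map $\HH_0(B)\to k$. If $\fq\neq\fp$, some element of $\HH_0(B)$ becomes zero in the homology of one of $K_v$ and $B(\fq)$, and a unit in that of the other. So $K_v\Lt_BB(\fq)$ is trivial. By Theorem~\ref{mathew}(ii), $K_v\Lt_BB(\fp)$ is nontrivial, and the same goes for $v'$. The homology of $B(\fp)$ is a graded field. By the K\"unneth formula, the derived tensor product of these two algebras over $B(\fp)$ is nontrivial. It equals $(K_v\Lt_BK_{v'})\Lt_BB(\fp)$.
\end{proof}

\section{Towards Theorem 1}
We begin with an all-or-nothing statement about a single even variable. Let $N$ be a semifree extension of $R$, and adjoin a variable $y$ of even degree $q>0$ with $\partial y\in N$. Put $M=N[y][w^{\pm1}]$. For $\lambda\in k$ there is a morphism $M\to K$ which is the augmentation on $N$, fixes $w$, and sends $y$ to $\lambda w^{q/2}$. Denote the resulting $M$-algebra by $K_\lambda$.

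\begin{Lemma}\label{all}
If $K_\lambda\Lt_MK_\mu$ is nontrivial for one pair $\lambda\neq\mu$ in $k$, then it is nontrivial for every such pair.
\end{Lemma}
\begin{proof}
Adjoin variables of positive degree to $N$ so as to obtain a resolution $F\to k$ of the augmentation. The cycle $\partial y$ has degree $q-1>0$, so $\partial y=\partial c$ for some $c\in F_q$. Lift $\mu$ to $\tilde\mu\in R$ and form
\[
G_\mu=F[y][w^{\pm1}][s],\qquad \partial s=y-c-\tilde\mu w^{q/2}.
\]
This algebra is obtained from $M$ by adjoining variables, so it computes derived tensor products over $M$. We may use the cycle $\partial s$ as a variable in place of $y$. Killing $s$ and $\partial s$ then gives a quasi-isomorphism $G_\mu\to F[w^{\pm1}]$. The composite $G_\mu\to K$ sends $y$ to $\mu w^{q/2}$, so $G_\mu$ resolves $K_\mu$. Hence $K_\lambda\Lt_MK_\mu$ is represented by
\[
(k\otimes_NF)[w^{\pm1}][s],\qquad \partial s=(\lambda-\mu)w^{q/2}-1\otimes c .
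\]

Put $T=\HH(k\otimes_NF)$, and let $\gamma\in T_q$ be the class of the cycle $1\otimes c$. By (\ref{odd}), the displayed algebra is trivial exactly when $(\lambda-\mu)w^{q/2}-\gamma$ is a unit in $T[w^{\pm1}]$. Grade this ring by the degree in $T$ alone. It is then nonnegatively graded, $(\lambda-\mu)w^{q/2}$ is a unit of degree~0, and $\gamma$ is homogeneous of positive degree. So their difference is a unit if and only if $\gamma$ is nilpotent. This condition does not involve $\lambda$ or $\mu$.
\end{proof}

The next result contains the main argument. It requires neither minimality nor finiteness of the set of variables.

\begin{Theorem}\label{key}
Let $A=R[X]$ be a semifree extension of $R$ and $z$ a cycle of even degree $p>0$. If $\HH(A)$ is the polynomial ring over $\HH_0(A)$ on the class of $z$, then $z$ is not decomposable.
\end{Theorem}
\begin{proof}
After a flat local extension we may assume that $k$ is large. Put $S=\HH_0(A)$. List the variables of degree less than $p$ as $x_1,\dots,x_r$, in order of nondecreasing degree. Let $A_{(i)}$ be the dg subalgebra $R[x_1,\dots,x_i]$. We prove by induction on $i\leq r$ that
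\begin{equation}\tag{$*_i$}
\mbox{the class of $z$ in $\HH(k\otimes_{A_{(i)}}A)$ is not nilpotent.}
\end{equation}
This suffices. Indeed, $k\otimes_{A_{(r)}}A$ is a semifree extension of $k$ whose variables all have degree at least $p$, and a decomposable element of degree $p$ maps to zero in it.

Lemma~\ref{fibre} gives $(*_0)$. Assume $(*_{i-1})$. By Lemma~\ref{point} there is a point $v$ of $A$ with
\[
v(x_1)=\dots=v(x_{i-1})=0\quad\mbox{and}\quad v(z)\neq0.
\]
If $v(x_i)=0$, then $v$ factors through $k\otimes_{A_{(i)}}A$, and $(*_i)$ follows. Otherwise $x_i$ has even degree $q$ with $0<q<p$, and $v(x_i)=\lambda w^{q/2}$ with $\lambda\neq0$.

Let $\zeta\in k$ be a root of unity of order $p/2$. Let $v'$ be the composite of $v$ with the automorphism $w\mapsto\zeta w$ of $K$. Then $v'$ is a point which kills $x_1,\dots,x_{i-1}$, and
\[
v'(z)=v(z),\qquad v'(x_i)=\mu w^{q/2},\quad\mbox{where }\mu=\zeta^{q/2}\lambda\neq\lambda .
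\]
Extend both $v$ and $v'$ to $B=A[w^{\pm1}]$ by sending $w$ to $w$. By hypothesis $\HH_1(B)=0$, and $\HH_0(B)=S[zw^{-p/2}]$ is a noetherian ring. The two morphisms agree on this ring. So $K_v\Lt_BK_{v'}$ is nontrivial by Corollary~\ref{meet}.

Now take $N=A_{(i-1)}$, $y=x_i$ and $M=A_{(i)}[w^{\pm1}]$. As $M$-algebras, $K_v=K_\lambda$ and $K_{v'}=K_\mu$. The algebra $K_\lambda\Lt_MK_\mu$ maps to $K_v\Lt_BK_{v'}$, so it is nontrivial. By Lemma~\ref{all}, $K_\lambda\Lt_MK_0$ is nontrivial as well.

Finally, $B$ is obtained from $M$ by adjoining variables. Hence $v$ induces a ring homomorphism
\[
\HH(k\otimes_{A_{(i)}}A)[w^{\pm1}]=\HH(B\Lt_MK_0)\longrightarrow\HH(K_\lambda\Lt_MK_0).
\]
It takes the class of $z$ to the unit $v(z)\otimes1$ of a nonzero ring. This proves $(*_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stiff}]
Let $R[X]$ be a minimal model of $R\to S$, and let $x\in X$ have odd degree $p+1\geq3$. Suppose that $A=R[X\setminus\{x\}]$ is closed under $\partial$. The element $z=\partial x$ is a decomposable cycle of $A$. Since $A[x]$ resolves $S$, the sequence (\ref{odd}) shows that $\HH_0(A)=S$ and that $z:\HH_{j-p}(A)\to\HH_j(A)$ is bijective for every $j\geq1$. Thus $\HH(A)=S[z]$, contrary to Theorem~\ref{key}.
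\end{proof}

\section{Vanishing depends on even degrees}
If $X$ is finite, a variable of highest degree occurs in the boundary of no variable. So Theorem~\ref{stiff} already gives part (i) of Theorem~\ref{even}. For the full statement we must allow infinitely many odd variables. The next lemma lets us rearrange them.

\begin{Lemma}\label{poly}
Let $A\subset A[x_0,x_1,\dots]$ be semifree extensions of $R$. Suppose that the $x_i$, finite or infinite in number, have nondecreasing odd degrees $\geq3$, and that the larger algebra resolves $S$. Then $\HH(A)$ is a polynomial ring over $S$ on the classes of cycles $u_0,u_1,\dots$, with $|u_i|=|x_i|-1$ and $u_0=\partial x_0$.
\end{Lemma}
\begin{proof}
Put $A^i=A[x_0,\dots,x_{i-1}]$ and $z_i=\partial x_i$. Fix a bound $b$. For $i$ large, or for $A^i$ the whole algebra if the list is finite, we have $\HH_j(A^i)=0$ for $0<j\leq b$.

Suppose that $A^{i+1}$ has no homology in odd degrees $j\leq b$. By (\ref{odd}), multiplication by $z_i$ maps $\HH_{j-|z_i|}(A^i)$ onto $\HH_j(A^i)$ for those $j$. Induction on $j$ shows that these modules vanish. Descending induction on $i$, with $b$ arbitrary, now shows that no $A^i$ has odd homology.

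By (\ref{odd}) again, $z_i$ is a nonzerodivisor on $\HH(A^i)$, with quotient $\HH(A^{i+1})$. We can therefore choose cycles $u_i\in A$ whose classes map to those of the $z_i$, starting with $u_0=z_0$. Let $U_i$ be an indeterminate of degree $|u_i|$, and consider the maps of graded $S$-algebras
\[
\psi_i:S[U_i,U_{i+1},\dots]\longrightarrow\HH(A^i),\qquad U_l\mapsto[u_l].
\]
In degrees $\leq b$ the map $\psi_i$ is bijective for large $i$. The elements $U_i$ and $[u_i]$ are nonzerodivisors of positive degree, and modulo them $\psi_i$ becomes $\psi_{i+1}$. So bijectivity in degrees $\leq b$ passes from $\psi_{i+1}$ to $\psi_i$, by induction on the degree. It follows that $\psi_0$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{even}]
By the remarks following (\ref{dev}), it is enough to exclude a minimal model $R[X]$ in which $X_n\neq\emptyset$ and all variables of degree above $n$ are odd.

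Suppose we have one. Choose $x_0\in X_n$, and list the variables of degree above $n$ as $x_1,x_2,\dots$, by nondecreasing degree. Let $A$ be the dg subalgebra generated by all the remaining variables. Lemma~\ref{poly} gives $\HH(A)=S[u_0,u_1,\dots]$, with $u_0=\partial x_0$. Adjoin to $A$ new odd variables $x_i'$, for $i\geq1$, with $\partial x_i'=u_i$. The result is a semifree extension with homology $S[u_0]$, in which $u_0$ is decomposable. This contradicts Theorem~\ref{key}.

Parts (i) and (ii) follow, since vanishing of the functors $\DD_j(S|R;-)$ is tested on residue fields.
\end{proof}

\section{Towards Theorem 3}
Write $\gr I$ for the grade of an ideal $I$. For a quasi-complete intersection $R\to R/I$, the formula below reduces to the known equality $\gr I=\ve_1-\ve_2$ \cite[\S1]{AHS}.

\begin{Proposition}\label{grade}
Let $R[X]$ be a minimal model of $R\to S=R/I$ with no variables of degree above~$4$. Then the highest nonzero homology module of the Koszul complex $R[X_1]$ is isomorphic to $S$, and
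\[
\gr I=\ve_1-\ve_2-3(\ve_4-\ve_3).
\]
Moreover $\ve_4>\ve_3$, unless both are zero.
\end{Proposition}
\begin{proof}
We remove the variables of degrees 4, 3 and 2, one at a time and in that order. We claim that the homology stays bounded and that its top module stays isomorphic to $S$. Let $D$ be the algebra before one such step and $D'$ the algebra after it. Let $t$ be the top degree of $\HH(D)$.

If the variable has even degree $q$, then (\ref{ev}) shows that $\HH(D')$ has top degree $t+q-1$, with the same top module.

If the variable has degree~3, let $z$ be its boundary. By (\ref{odd}), $z$ acts bijectively on $\HH(D')$ in high degrees. Suppose that $\HH(D')$ is unbounded. After a flat local extension which makes $k$ large, Lemmas~\ref{fibre} and~\ref{point} provide a point $v$ with $v(z)\neq0$. But $z$ is decomposable of degree~2, so it lies in $\fm D'+(X_1)^2$, and every point kills it. Thus $\HH(D')$ is bounded. Now (\ref{odd}) shows that its top degree is $t-3$, again with the same top module.

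It follows that the homology of $R[X_1,X_2]$ has top degree $3(\ve_4-\ve_3)$. If this number is zero, then $R[X_1,X_2]$ is itself a minimal model, so $\ve_3=\ve_4=0$ by (\ref{dev}). The homology of $R[X_1]$ has top degree $3(\ve_4-\ve_3)+\ve_2$. By grade sensitivity of the Koszul complex, this equals $\ve_1-\gr I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
By Theorem~\ref{even} the dimension is at most~4. Replacing $R$ by a localized polynomial ring over it does not change $\DD_n$ for $n\geq2$. So we may assume that $S=R/I$. Put $\ve_n(\fq)=\dim_{k(\fq)}\DD_n(S|R;k(\fq))$ for $\fq\in\Spec S$.

Let $\fq'\subset\fq$ be primes containing $I$. By Proposition~\ref{grade}, the top Koszul homology of $I_\fq$ is $S_\fq$. It stays nonzero at $\fq'$, so $\gr I_{\fq'}=\gr I_\fq$. Thus $\ve_1-\ve_2-3(\ve_4-\ve_3)$ has the same value at both primes. So does $\ve_1-\ve_2-(\ve_4-\ve_3)$, which up to sign is the Euler characteristic of the cotangent complex.

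Hence $\ve_4-\ve_3$ is constant on the connected noetherian space $\Spec S$. It vanishes at $\fp$, so it vanishes everywhere. The last assertion of Proposition~\ref{grade} gives $\ve_3=\ve_4=0$ at every prime.
\end{proof}

\section{More about stiffness}
The restrictions on the degree in Definition~1 cannot be dropped. In the example of the Introduction, neither $x_1$, of degree~1, nor $y$, of degree~2, occurs in the boundary of a variable.

It also matters that $S$ is a ring, and not just a dg algebra with bounded homology. Take $\Q[y,x]$ with $|y|=2$, $|x|=5$, $\partial y=0$ and $\partial x=y^2$. This algebra is minimal, its homology is $\Q[y]/(y^2)$, and its last variable is odd. On $A=\Q[y]$ the two points $y\mapsto\pm w$ agree on $z=y^2$, but they are told apart by $\HH(A)$. In Theorem~\ref{key} there is no homology left to tell them apart, because $S$ lives in degree~0.

Finally, even dimensions cannot be excluded by arguments which ignore the noetherian hypothesis. Let $P=\Q[[t_1,t_2,t_3]]$, let $E$ be the injective hull of its residue field, and let $R=P\ltimes E$. This ring is not noetherian. The Koszul complex of $t_1,t_2,t_3$ over $R$ has homology $\Q$ in degrees 0 and~3, and none elsewhere. One variable of degree~4 completes it to a resolution of $\Q$. So $R\to\Q$ has Andr\'e--Quillen dimension~4.

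\begin{Question}
Does Andr\'e--Quillen dimension~4 occur for a surjection of noetherian local $\Q$-algebras? If it does, Theorem~\ref{four} allows us to localize at a minimal prime of the target, and so to take the target artinian. By the proof of Proposition~\ref{grade}, the complex $R[X_1,X_2]$ would then have no homology in degree~1, and its last homology module would be a copy of the target, in a positive degree divisible by~3.
\end{Question}

\begin{thebibliography}{99}
\bibitem{An} M. Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Grundlehren Math. Wiss. 206, Springer, 1974.
\bibitem{YA} Y. Andr\'e, La conjecture du facteur direct, \emph{Publ. Math. IH\'ES} 127 (2018), 71--93.
\bibitem{Av} L. L. Avramov, Locally complete intersection homomorphisms and a conjecture of Quillen on the vanishing of cotangent homology, \emph{Ann. of Math.} 150 (1999), 455--487.
\bibitem{AH} L. L. Avramov and S. Halperin, On the non-vanishing of cotangent homology, \emph{Comment. Math. Helv.} 62 (1987), 169--184.
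\bibitem{AHS} L. L. Avramov, I. B. Henriques and L. M. \c{S}ega, Quasi-complete intersection homomorphisms, \emph{Pure Appl. Math. Q.} 9 (2013), 579--612.
\bibitem{AI} L. L. Avramov and S. Iyengar, Andr\'e--Quillen homology of algebra retracts, \emph{Ann. Sci. \'Ecole Norm. Sup.} 36 (2003), 431--462.
\bibitem{BI} B. Briggs and S. B. Iyengar, Rigidity properties of the cotangent complex, \emph{J. Amer. Math. Soc.} 36 (2023), 291--310.
\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie, \emph{Publ. Math. IH\'ES} 11 (1961).
\bibitem{H} S. Halperin, Finiteness in the minimal models of Sullivan, \emph{Trans. Amer. Math. Soc.} 230 (1977), 173--199.
\bibitem{L} J. Lurie, \emph{Higher Algebra}, 2017.
\bibitem{M} A. Mathew, Residue fields for a class of rational $E_\infty$-rings and applications, \emph{J. Pure Appl. Algebra} 221 (2017), 707--748.
\bibitem{Q} D. Quillen, On the (co-)homology of commutative rings, \emph{Proc. Sympos. Pure Math.} 17, Amer. Math. Soc., 1970, 65--87.
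\bibitem{Sch} T. Sch\"urg, Quillen's finiteness conjecture for the cotangent complex in positive characteristic, arXiv:2610.03208.
\bibitem{SS} A.-M. Simon and J. R. Strooker, Stiffness of finite free resolutions and the Canonical Element Conjecture, arXiv preprint, January 2003.
\bibitem{SW} A. J. Soto Levins and R. Watson, Large homomorphisms on the homotopy Lie coalgebra, arXiv:2605.03813.
\end{thebibliography}
\end{document}
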